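# Vanishing viscosity and large deviations across intersecting discontinuities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vanishing viscosity method converges for coercive Hamilton–Jacobi equations whose Hamiltonian jumps across interfaces meeting in strata of arbitrary codimension. No convexity is assumed. The limit is described by a viscous equation in the variables normal to each stratum. For convex Hamiltonians we obtain a variational formula, and we deduce the Freidlin–Wentzell principle for diffusions with piecewise continuous drift. In contrast with the case of one interface, the limit need not be the maximal Ishii solution, even for convex Hamiltonians.

## 1. Introduction

Consider
$$u_t+H(x,Du)=\varepsilon\,\mathrm{tr}(A(x)D^2u)\quad\text{in }(0,\infty)\times\mathbb R^d,\qquad u(0,\cdot)=g. \tag{1}$$
If $H$ is discontinuous in $x$, the equation with $\varepsilon=0$ may have many viscosity solutions in Ishii's sense. Do the solutions of (1) converge as $\varepsilon\to0$, and to what?

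### Previous results

Barles, Briani and Chasseigne [BBC] raised this question for two half-spaces. Imbert and Nguyen [IN] proved that, for quasi-convex Hamiltonians, the limit is the maximal Ishii solution; see also [BBCI]. Lions and Souganidis [LS] proved convergence without convexity, and Morfe [Mo] obtained rates at junctions. The comparison theory was extended in [BC, FIM]. These convergence results concern a junction of codimension one, where a Kirchhoff condition survives in the limit.

In higher codimension there is a theory of stratified control problems [BH, BC], and such problems arise in first-order homogenization [ALB]. That theory does not identify the limit of (1). To my knowledge, convergence was open even for convex, piecewise constant Hamiltonians on the four quadrants of the plane.

On the probabilistic side, Boué, Dupuis and Ellis [BDE] and Chiang and Sheu [CS] proved the small-noise large deviation principle for a drift that jumps across one hyperplane. Intersecting boundaries were treated for lattice processes of queueing type in [DE, IR].

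### Assumptions

A *chamber* of a finite family of hyperplanes is a component of the complement of their union.

**(A)** $A$ is symmetric, bounded, uniformly continuous and uniformly positive definite.

**(H)** $H$ is measurable, and locally Lipschitz in $p$ uniformly in $x$. For some $m\in[1,2]$ and $c,C>0$,
$$c|p|^m-C\le H(x,p)\le C(1+|p|^m).$$

**(S)** $\mathbb R^d$ is covered by a sequence of $C^1$ charts $\Psi:U\to\mathbb R^d$, each equipped with a finite family of affine hyperplanes. For every chamber $Q$, $H$ agrees on $\Psi^{-1}(Q)\times\mathbb R^d$ with a function $H_Q$ continuous on $U\times\mathbb R^d$.

Any number of interfaces may meet at a point. No compatibility between the $H_Q$ is required.

Given $x$, take the first chart containing it. Compose with an affine map so that $\Psi(x)=0$ and $D\Psi(x)=I$, and keep only the hyperplanes through $0$. Let $T_x$ be their intersection, with $T_x=\mathbb R^d$ if there are none. Define $H_x(\xi,p)=H_Q(x,p)$ for $\xi$ in the cone corresponding to $Q$.

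For $p\in T_x$ and $\lambda\in\mathbb R$, the *frozen equation* is
$$H_x(y,p+Dw)-\mathrm{tr}(A(x)D^2w)=\lambda,\qquad y\in T_x^\perp. \tag{2}$$
A *subprofile* (*superprofile*) for $(x,p,\lambda)$ is a globally Lipschitz subsolution (supersolution) of (2) in Ishii's sense. Set
$$\bar H(x,p)=\inf\{\lambda:\text{ a subprofile exists}\},\qquad L(x,v)=\sup_{p\in T_x}\big(p\cdot v-\bar H(x,p)\big)$$
for $v\in T_x$, and $L(x,v)=\infty$ otherwise. Away from the interfaces, $\bar H=H$.

### Results

Assume (A), (H) and (S). Write $S_t^\varepsilon g$ for the solution of (1), as constructed in Proposition 6.

**Theorem A (convergence).** For every Lipschitz $g$, $S_t^\varepsilon g(x)$ converges as $\varepsilon\to0$, locally uniformly on $[0,\infty)\times\mathbb R^d$, to a Lipschitz Ishii solution $S_tg(x)$. Equi-Lipschitz data converging locally uniformly to $g$ give the same limit. The maps $S_t$ form an order-preserving semigroup of sup-norm contractions.

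**Theorem B (convex case).** If $H$ is convex in $p$, then
$$S_tg(x)=\min\Big\{g(\gamma(0))+\int_0^tL(\gamma,\dot\gamma)\,ds:\ \gamma\text{ absolutely continuous},\ \gamma(t)=x\Big\}.$$

**Theorem C (large deviations).** Let $b$ be a bounded vector field, piecewise continuous in the sense of (S), and let
$$dX^\varepsilon=b(X^\varepsilon)\,dt+\sqrt{2\varepsilon A(X^\varepsilon)}\,dW,\qquad X^\varepsilon_0=x_0.$$
Define $L$ from $H(x,p)=A(x)p\cdot p-b(x)\cdot p$. Then $X^\varepsilon$ satisfies the large deviation principle in $C([0,T];\mathbb R^d)$ with speed $1/\varepsilon$ and good rate function
$$I(\gamma)=\int_0^TL(\gamma,-\dot\gamma)\,dt$$
for absolutely continuous $\gamma$ starting at $x_0$, and $I=\infty$ otherwise.

For a Lipschitz function $w$, let $w_-(y)$ and $w_+(y)$ be the lower and upper limits of $w(ry)/r$ as $r\to\infty$.

**Theorem D (non-convex case).** Suppose that $A$ is constant and that (S) holds with $\Psi=\mathrm{id}$ and one locally finite family of hyperplanes. Then $S_tg(x)$ is the unique Lipschitz function $u$ with $u(0,\cdot)=g$ that has the following two properties at every $(t,x)$ with $t>0$. Here $\tau\in\mathbb R$, $z,p\in T_x$, $y\in T_x^\perp$, and
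$$e(s,z,y)=u(t+s,x+z+y)-u(t,x)-\tau s-p\cdot z .$$

1. If $w$ is a superprofile for $(x,p,\lambda)$ and $e\le w_-(y)+o(|s|+|z|+|y|)$, then $\tau+\lambda\le0$.
2. If $w$ is a subprofile for $(x,p,\lambda)$ and $e\ge w_+(y)-o(|s|+|z|+|y|)$, then $\tau+\lambda\ge0$.

**Proposition E.** There is a convex Hamiltonian, independent of $x$ in each quadrant of $\mathbb R^2$, for which the limit depends on the constant matrix $A$. For $A=I$ the limit is not the maximal Ishii solution.

We do not treat cusps, discontinuous $A$, or rates of convergence.

### Method

The starting idea is that of Kulik and Pilipenko [KP]. To find a zero-noise limit near a singular hyperplane, they magnify the normal variable until the noise has size one, freeze the tangential variables, and use the stationary behaviour of the frozen system. Equation (2) is the nonlinear counterpart of their frozen equation.

Their argument needs ergodicity of the frozen system, which is unavailable here. We use dilation invariance instead. If two subsequential limits are strictly ordered away from a stratum, the order survives when one of them is dilated. It can then be carried down to the viscous scale of each sequence separately. There both have viscosity one, and the maximum principle applies.

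The tangential doubling and blow-up follow [LS, FIM]. The dilation argument is a variant of the sliding method [BN], and the passage through scales is in the spirit of [AL].

## 2. Limit solutions of flat models

A *model* on $\mathbb R^N$ consists of:

- a finite family of affine hyperplanes;
- a continuous function $F_Q:\mathbb R^N\to\mathbb R$ for each chamber $Q$;
- a constant symmetric matrix $B\ge0$, positive definite on the span of the normals.

The *rank* of a point is the dimension of the span of the normals to the hyperplanes containing it. A model is *central* if all its hyperplanes contain $0$. Near any point, a model is a translate of a central one.

A continuous function $u$ is an *$(\varepsilon,\eta)$-subsolution of level $a$* if the following holds. Whenever $\theta\in C^2$ and $u-\theta$ has a local maximum at $X$, there is a chamber $Q$ with $\mathrm{dist}(X,Q)\le\varepsilon\eta$ such that, at $X$,
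$$F_Q(D\theta)-\varepsilon\,\mathrm{tr}(BD^2\theta)\le a+\eta(1+\varepsilon|D^2\theta|). \tag{3}$$
For supersolutions, use local minima and the lower bound $a-\eta(1+\varepsilon|D^2\theta|)$. When $\eta=0$, these are Ishii's definitions. The substitution $u\mapsto-u$, $F_Q\mapsto-F_Q(-\cdot)$ exchanges the two notions, so each statement below has a dual.

A *limit subsolution of level $a$ and bound $M$* in an open set $\Omega$ is a locally uniform limit of $M$-Lipschitz $(\varepsilon_n,\eta_n)$-subsolutions of level $a$, defined on open sets exhausting $\Omega$, with $\varepsilon_n,\eta_n\to0$.

Write $R_ru(X)=u(rX)/r$. The following facts come from the definition, a diagonal argument, and the usual stability of strict maxima.

**(P1)** Limit subsolutions of given level and bound are closed under locally uniform convergence, also on exhausting domains.

**(P2)** Adding a $C^2$ function with gradient at most $\kappa\le1$ raises the bound by at most $\kappa$ and the level by at most $\omega(\kappa)$. Here $\omega$ is a modulus of continuity for the $F_Q$ on the ball of radius $M+1$.

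**(P3)** In a central model, $R_r$ takes $(\varepsilon,\eta)$-subsolutions to $(\varepsilon/r,\eta)$-subsolutions. Hence it preserves limit subsolutions.

**(P4)** A locally uniform limit of $(1,\eta_n)$-subsolutions with $\eta_n\to0$ is a $(1,0)$-subsolution.

In a central model write $X=(z,y)$, where $z$ lies in the intersection of the hyperplanes and $y\in\mathbb R^k$ is orthogonal to it. The *reduced model with slope $p$* is the model on $\mathbb R^k$ with functions $F_Q(p,\cdot)$ and matrix $B_{yy}>0$. In it, every $y\ne0$ has rank less than $k$.

**(P5)** If $h$ is a limit subsolution of the reduced model, then $p\cdot z+h(y)$ is a limit subsolution of the full model, of the same level.

To check (P5), let $\theta$ touch $p\cdot z+h_n(y)$ from above at $(z_1,y_1)$. Restrict $\theta-p\cdot z$ to the plane $z=z_1+B_{zy}B_{yy}^{-1}(y-y_1)$. The restriction $\chi$ touches $h_n$ from above. At the contact point, $D\theta=(p,D\chi)$, $|D^2\chi|\le C|D^2\theta|$, and
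$$\mathrm{tr}(BD^2\theta)=\mathrm{tr}(B_{yy}D^2\chi)+\mathrm{tr}\big((B_{zz}-B_{zy}B_{yy}^{-1}B_{yz})D^2_{zz}\theta\big).$$
The last term is nonnegative, so (3) holds with $C\eta_n$ in place of $\eta_n$.

**Lemma 1 (freezing).** In a central model, let $u$ be a limit subsolution of level $a$ and bound $M$ near $(\bar z,0)$. Let $\theta(z)$ be $C^2$, and suppose $\bar z$ is the only maximizer of $u(\cdot,0)-\theta$ in a small closed ball $Z$ centred at $\bar z$. For every $\delta>0$, the function
$$\phi(y)=\max_{z\in Z}\big(u(z,y)-\theta(z)\big)$$
is, near $0$, a limit subsolution of level $a+\delta$ and bound $M$ of the reduced model with slope $D\theta(\bar z)$.

*Proof.* Define $\phi_n$ in the same way from the approximations $u_n$. These functions are $M$-Lipschitz and converge to $\phi$. For small $|y|$ and large $n$, every maximizer $z_n$ is as close to $\bar z$ as we wish.

If $\chi$ touches $\phi_n$ from above at $y$, then $\theta+\chi$ touches $u_n$ from above at $(z_n,y)$. Apply (3). The gradient has norm at most $M$, so replacing $D\theta(z_n)$ by $D\theta(\bar z)$ costs at most $\delta$. The terms containing $D^2\theta$ are $O(\varepsilon_n)$. ∎

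For $k=0$, the lemma says that $F(D\theta(\bar z))\le a$.

## 3. The local comparison principle

In the next three lemmas the model is central, on $\mathbb R^k$, with $B>0$ and at least one hyperplane.

**Lemma 2 (equal viscosities).** Let $w$ be a Lipschitz $(1,0)$-subsolution of level $a$, and $w'$ a Lipschitz $(1,0)$-supersolution of level $b$, on $\mathbb R^k$. If $w-w'\le o(|y|)$ at infinity, then $b\le a$.

*Proof.* Let $n_1,\dots,n_J$ be the unit normals. For small $\kappa>0$ put
$$\theta(y)=2\kappa\sqrt{1+|y|^2}-\frac\kappa J\sum_{i=1}^J\sqrt{(n_i\cdot y)^2+\kappa^4}.$$
Then $\theta\ge\kappa|y|$ and $|D\theta|\le3\kappa$. Thus $w-w'-\theta$ attains its maximum at some $\bar y$.

Double the variables and apply the theorem on sums [CIL, Theorem 3.2]. This gives chambers $Q,Q'$ whose closures contain $\bar y$, and vectors $q,q'$ bounded by the Lipschitz constants, such that
$$q-q'=D\theta(\bar y),\qquad F_Q(q)-F_{Q'}(q')-\mathrm{tr}(BD^2\theta(\bar y))\le a-b.$$
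We have $-\mathrm{tr}(BD^2\theta)\ge-C\kappa$ everywhere, and $-\mathrm{tr}(BD^2\theta)\ge c/\kappa-C\kappa$ on the hyperplanes. For small $\kappa$, therefore, $\bar y$ lies on no hyperplane and $Q=Q'$. Hence $b-a\le\omega(3\kappa)+C\kappa$. Let $\kappa\to0$. ∎

**Lemma 3 (descent to the viscous scale).** Let $\Lambda$ be continuous and positively homogeneous of degree one.

(i) Let $f_n$ be equi-Lipschitz on the closed unit ball, with $f_n(0)=0$. Suppose $f_n\to f$ and $f<\Lambda$ away from $0$. Put
$$\rho_n=\max\{|y|:\ |y|\le1,\ f_n(y)\ge\Lambda(y)\}.$$
Then $\rho_n\to0$. If $\tilde f$ is a limit of $R_{\rho_n}f_n$ along a subsequence with $\rho_n>0$, then $\tilde f-\Lambda$ has a global maximum at a nonzero point.

(ii) Let $\mathcal U$ be the set of limit subsolutions on $\mathbb R^k$ of level $a$ and bound $M$ that vanish at $0$. Suppose that $\tilde f-\Lambda$ has no local maximum away from $0$ for any $\tilde f\in\mathcal U$. If some $f\in\mathcal U$ satisfies $f\le\Lambda$, then there is an $M$-Lipschitz $(1,0)$-subsolution $w$ of level $a$ on $\mathbb R^k$ with $w\le\Lambda$ outside a ball.

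*Proof.* (i) Uniform convergence on annuli gives $\rho_n\to0$. The function $\tilde f-\Lambda$ is nonpositive for $|y|\ge1$, and it vanishes at $0$ and at some unit vector. If its maximum is zero, it is attained at that unit vector. If the maximum is positive, it is not attained at $0$.

(ii) The hypothesis gives $f<\Lambda$ away from $0$. Apply (i) to approximations $f_n$ of $f$, normalized by $f_n(0)=0$. If $\rho_n/\varepsilon_n\to\infty$ along a subsequence, then by (P3) a limit of $R_{\rho_n}f_n$ belongs to $\mathcal U$. By (i), this contradicts the hypothesis.

Thus $\rho_n\le K\varepsilon_n$ for some $K$, and $R_{\varepsilon_n}f_n\le\Lambda$ for $K\le|y|\le1/\varepsilon_n$. By (P3) and (P4), any subsequential limit of $R_{\varepsilon_n}f_n$ is the required $w$. ∎

**Lemma 4 (sliding).** Let $\mathcal V$ be the set of limit supersolutions on $\mathbb R^k$ of level $b$ and bound $M$ that vanish at $0$. Let $\mathcal U$ be any equi-Lipschitz family of functions vanishing at $0$, closed under locally uniform limits and under all $R_r$. Assume:

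**(N)** For $f\in\mathcal U$ and $h\in\mathcal V$, the function $f-h$ has no local maximum away from $0$.

Suppose $f\le h$ for some $f\in\mathcal U$ and $h\in\mathcal V$. Then there is an $M$-Lipschitz $(1,0)$-supersolution $w$ of level $b$ with $f\le w_-$. Moreover, $\tilde f-w_-$ has no local maximum away from $0$ for any $\tilde f\in\mathcal U$.

*Proof.* Both families are compact and dilation invariant. Define
$$\mu(s)=\sup_{y\ne0}\frac{R_sf(y)-h(y)}{|y|},\qquad s>0.$$
This function is continuous, because
$$|R_sf(y)-R_{s'}f(y)|\le2\,\mathrm{Lip}(f)\,|y|\,|s-s'|/s.$$

We claim that $\mu$ never vanishes. If $\mu(s)=0$, take a maximizing sequence $y_j$ and pass to limits in $R_{s|y_j|}f$, $R_{|y_j|}h$ and $y_j/|y_j|$. This gives $\tilde f\in\mathcal U$ and $\tilde h\in\mathcal V$ with $\tilde f\le\tilde h$ and equality at a unit vector, contrary to (N).

Since $\mu(1)\le0$, it follows that $\mu(s)<0$ for all $s$. Hence
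$$f\le\Lambda:=\sup_{s>0}R_sf\le h.$$
The function $\Lambda$ is Lipschitz and homogeneous. By compactness, at each point it is touched from below by a member of $\mathcal U$. So (N) implies that $\Lambda-\tilde h$ has no local maximum away from $0$ for any $\tilde h\in\mathcal V$. The dual of Lemma 3(ii) now gives $w$ with $w\ge\Lambda$ outside a ball. Therefore $w_-\ge\Lambda\ge f$.

Finally, every limit of $R_rw$ as $r\to\infty$ belongs to $\mathcal V$, by (P3). Thus $w_-$ is touched from above at each point by a member of $\mathcal V$, and (N) gives the last assertion. ∎

**Theorem 5 (local comparison).** In any model, let $u$ be a limit subsolution of level $a$ and $v$ a limit supersolution of level $b$. If $u-v$ has a local maximum, then $b\le a$.

No relation between the two sequences of viscosities is assumed.

*Proof.* We use induction on the rank $k$ of the maximum point. We may assume that this point is $0$ and that the model is central. Suppose $a<b$. Add $|X|^2$ to $v$, shrink the neighbourhood, and lower $b$ slightly using (P2). The maximum is now strict. Let $M$ be a common bound.

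*Step 1: freeze the tangential variables.* Maximize
$$u(z,y)-v(z',y)-\frac{|z-z'|^2}{2\alpha}$$
over a small closed neighbourhood of the origin. As $\alpha\to0$, the maximizers tend to the origin. Fix $\alpha$ and an interior maximizer $(\bar z,\bar z',\bar y)$.

The function $u(z,y)-v(z+\bar z'-\bar z,y)$ has a local maximum at $(\bar z,\bar y)$. The model is invariant under translations in $z$, so the induction hypothesis forces $\bar y=0$.

Put $p=(\bar z-\bar z')/\alpha$. For small $\zeta,\zeta',y$, maximality gives
$$u(\bar z+\zeta,y)-u(\bar z,0)-p\cdot\zeta-\frac{|\zeta|^2}\alpha\ \le\ v(\bar z'+\zeta',y)-v(\bar z',0)-p\cdot\zeta'+\frac{|\zeta'|^2}\alpha .$$
Taking extrema over a small closed ball, define
$$\phi(y)=\max_\zeta\Big[u(\bar z+\zeta,y)-u(\bar z,0)-p\cdot\zeta-\frac{2|\zeta|^2}\alpha\Big],$$
$$\psi(y)=\min_\zeta\Big[v(\bar z'+\zeta,y)-v(\bar z',0)-p\cdot\zeta+\frac{2|\zeta|^2}\alpha\Big].$$
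Then $\phi\le\psi$ and $\phi(0)=\psi(0)=0$. At $y=0$, both extrema are attained only at $\zeta=0$.

Choose $a<a'<b'<b$. By Lemma 1, near $0$ the function $\phi$ is a limit subsolution of level $a'$, and $\psi$ a limit supersolution of level $b'$, of the reduced model with slope $p$. If $k=0$, this says $b'\le F(p)\le a'$, a contradiction. This starts the induction. Now let $k\ge1$.

*Step 2: pass to viscosity one.* Choose $r_j\to0$ such that $R_{r_j}\phi\to f$ and $R_{r_j}\psi\to h$. For the reduced model, let $\mathcal U$ be as in Lemma 3(ii) with level $a'$, and $\mathcal V$ as in Lemma 4 with level $b'$. Then $f\in\mathcal U$, $h\in\mathcal V$ and $f\le h$. The induction hypothesis gives (N).

Lemma 4 provides a $(1,0)$-supersolution $w'$ of level $b'$ such that $\Lambda=w'_-$ satisfies the hypotheses of Lemma 3(ii). That lemma provides a $(1,0)$-subsolution $w$ of level $a'$ with $w\le w'_-$ outside a ball.

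The functions $R_rw'$ are equi-Lipschitz, so $w'_-\le w'+o(|y|)$ at infinity. Lemma 2 now gives $b'\le a'$, a contradiction. ∎

## 4. Proof of Theorem A

The following estimate is proved in the appendix.

**Proposition 6.** Let $0<\varepsilon\le1$, and let $g$ have bounded derivatives of orders one to three. Then (1) has a unique Lipschitz solution belonging to $W^{2,1}_{q,\mathrm{loc}}$ for all $q<\infty$. Its space-time Lipschitz constant is bounded in terms of $\|Dg\|_\infty+\varepsilon\|D^2g\|_\infty$, uniformly in $\varepsilon$. The solution map preserves order, commutes with constants, and is a sup-norm contraction.

We extend $S_t^\varepsilon$ to Lipschitz data by continuity. Mollifying Lipschitz data at scale $\varepsilon$ changes the solutions by $O(\varepsilon)$ and makes them equi-Lipschitz. We use this replacement without further comment.

The *tangent model at $x$* is the model on $\mathbb R^{1+d}$ with the hyperplanes of $H_x$ extended in time, and with
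$$F_Q(\tau,p)=\tau+H_Q(x,p),\qquad B=\mathrm{diag}(0,A(x)).$$
A *blow-up* of $u$ at $X_0$ is a subsequential limit of $(u(X_0+rX)-u(X_0))/r$ as $r\to0$.

**Lemma 7.** Let $u_n\to u$ be $M$-Lipschitz solutions of (1) with $\varepsilon_n\to0$. Every blow-up of $u$ at $(t_0,x_0)$ is both a limit subsolution and a limit supersolution of the tangent model, with level $0$ and bound $2M$. If $t_0=0$, this holds in $\{t>0\}$.

*Proof.* The gradients $Du_n$ are continuous and the interfaces are null sets. By the maximum principle for strong solutions [Li, Chapter VII], $u_n$ satisfies Ishii's viscosity inequalities, with the Hamiltonian of some adjacent chamber.

Let $\Psi$ be the normalized chart at $x_0$, and $\Psi_n$ its mollification at scale $\varepsilon_n$. Since $\Psi\in C^1$, we have, uniformly near $x_0$,
$$|\Psi_n-\Psi|=o(\varepsilon_n),\qquad|D\Psi_n-D\Psi|=o(1),\qquad\varepsilon_n|D^2\Psi_n|=o(1).$$
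On a fixed small ball, $\tilde u_n(t,\xi)=u_n(t_0+t,\Psi_n^{-1}(\xi))$ is well defined and $2M$-Lipschitz.

If $\theta$ is a test function for $\tilde u_n$, then $\theta\circ\Psi_n$ is one for $u_n$. Its spatial Hessian is $D\Psi_n^TD^2\theta\,D\Psi_n+D\theta\cdot D^2\Psi_n$. Recall that $D\Psi(x_0)=I$ and that $A$ and the $H_Q$ are continuous. Hence, for every $\eta>0$, there is a ball on which $\tilde u_n$ is an $(\varepsilon_n,\eta)$-subsolution and supersolution of level $0$ for all large $n$.

The limit of $\tilde u_n$ has the same blow-ups at $0$ as $u$ has at $(t_0,x_0)$. Conclude by (P3) and a diagonal argument. ∎

Call a Lipschitz function on $[0,\infty)\times\mathbb R^d$ an *admissible subsolution* if all its blow-ups at positive times are limit subsolutions of level $0$ of the tangent models, with a common bound. Define admissible supersolutions dually.

**Lemma 8.** If $u$ is an admissible subsolution, $v$ an admissible supersolution, and $u\le v$ at $t=0$, then $u\le v$.

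*Proof.* Otherwise there are $T,\delta>0$ such that, for all small $\kappa>0$,
$$u-v-\frac\delta{T-t}-\kappa\sqrt{1+|x|^2} \tag{4}$$
has a maximum at a point with $0<t<T$. Blow up $u$ and $v$ there along a common sequence. The limits satisfy $U\le V+\tau t+q\cdot x$, with equality at $0$, where $\tau\ge\delta/T^2$ and $|q|\le\kappa$.

The right side is a limit supersolution of level $\tau-\omega(\kappa)$. This is positive for small $\kappa$, contradicting Theorem 5. ∎

*Proof of Theorem A.* Proposition 6 gives compactness. By Lemma 7, each subsequential limit is an admissible subsolution and supersolution with initial value $g$. By Lemma 8, all such limits coincide. The same argument covers varying data.

Standard stability shows that the limit is an Ishii solution. Order preservation and contraction pass to the limit. The semigroup property follows from convergence with varying data. ∎

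A diagonal argument also shows that $S_t$ is continuous under locally uniform convergence of equi-Lipschitz data.

## 5. Proof of Theorem D

*Necessity.* Let $u(t,x)=S_tg(x)$, and assume the hypothesis of property 1. Take a blow-up $U$ of $u$ at $(t,x)$, and a limit $h$ of $R_rw$ as $r\to\infty$. Then
$$U\le\tau s+p\cdot z+h(y),$$
with equality at $0$. By (P3) and (P5), the right side is a limit supersolution of level $\tau+\lambda$. Lemma 7 and Theorem 5 give $\tau+\lambda\le0$. Property 2 is dual.

*Uniqueness.* Let $u$ be Lipschitz with property 1.

**Claim.** Let $X_0$ have positive time. Suppose that, near $X_0$, $v$ is a limit supersolution of level $b>0$ of the tangent model centred at $X_0$. Then $u-v$ has no local maximum at $X_0$.

We use induction on the rank $k$. As in Section 3, $z$ now includes time and $p$ includes the time slope.

Suppose there is a local maximum, and put $\delta=b/6$. After adding $|X-X_0|^2$ to $v$, the maximum is strict, and $v$ has level $b-\delta$ and some bound $M$. Work in a ball where each $H_Q(x,\cdot)$ differs from $H_Q(x_0,\cdot)$ by at most $\delta$ on gradients of norm at most $2M+2$. The interfaces are flat and $A$ is constant, so changing the base point in this ball costs at most $\delta$ in the level. By induction:

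(∗) If $v'$ is a limit supersolution of level greater than $\delta$ and bound $2M+2$, then $u-v'$ has no local maximum at a point of the ball with $y\ne0$.

Repeat Step 1 of Theorem 5, using (∗) to obtain $\bar y=0$. We get $\bar z$, a slope $p$ with $|p|\le M$, and functions $\phi\le\psi$. Here $\psi$ is a limit supersolution of level $b-2\delta$. If $k=0$, this contradicts property 1 at $\bar z$.

For $k\ge1$, let $\mathcal U$ be the set of blow-ups of $\phi$ at $0$, and take $\mathcal V$ with level $b-2\delta$. We verify (N). Suppose $f-h$ has a local maximum at $y_0\ne0$. Then, along a sequence $r\to0$,
$$u(z,y)-\Big[p\cdot z+\frac{2|z-\bar z|^2}\alpha+R_{1/r}\big(h+|\cdot-y_0|^2\big)(y)\Big]$$
has a local maximum at $(z_r,y_r)$, with $z_r\to\bar z$ and $y_r/r\to y_0$. The gradients of the two quadratic terms tend to zero there. By (P2), (P3) and (P5), the bracket is locally a limit supersolution of level $b-3\delta$. This contradicts (∗).

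Choose $r_j\to0$ with $R_{r_j}\phi\to f$ and $R_{r_j}\psi\to h$. Lemma 4 gives $w$ with $f<w_-$ away from $0$. Apply Lemma 3(i) to $f_j=R_{r_j}\phi$ and $\Lambda=w_-$. Any limit of $R_{\rho_j}f_j$ would belong to $\mathcal U$, so the last assertion of Lemma 4 forces $\rho_j=0$ for large $j$. Thus $\phi\le w_-$ near $0$, and
$$u(\bar z+\zeta,y)\le u(\bar z,0)+p\cdot\zeta+w_-(y)+2|\zeta|^2/\alpha .$$
At $(\bar z,0)$, the function $w$ is a superprofile with $\tau+\lambda=b-3\delta>0$. This contradicts property 1 and proves the claim.

Now let $v(t,x)=S_tg(x)$. For every $\delta'>0$ and every point, $v$ is a limit supersolution of level $-\delta'$ of the tangent model in some neighbourhood of that point. The penalization (4) and the claim therefore give $u\le v$. Dually, property 2 gives $u\ge v$. ∎

## 6. Proof of Theorem B

We first record two facts. Along an absolutely continuous curve, $\dot\gamma\in T_\gamma$ almost everywhere. Indeed, for each of the countably many charts and hyperplanes $\{\ell=0\}$, the derivative of $\ell\circ\Psi\circ\gamma$ vanishes almost everywhere on its zero set.

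Also, $L$ is Borel. On each stratum of a chart, the least level of an $M$-Lipschitz subprofile is lower semicontinuous in $(x,p)$, by compactness and stability. So, for tangent velocities, $L$ is a countable supremum of upper semicontinuous functions.

Let $C_R=\sup\{|H(x,p)|:x\in\mathbb R^d,\ |p|\le R\}$. The profile $w=0$ shows that $L\ge-C_0$. Define
$$E^K_t(x,x')=S_t\big(K|\cdot-x|\big)(x'),\qquad E_t=\sup_KE^K_t.$$
The functions $E^K$ are jointly continuous and increase with $K$. Monotonicity and the semigroup property give
$$S_tg(x')\le g(x)+E_t(x,x'),\qquad E_{s+t}(x,x'')\le E_s(x,x')+E_t(x',x''). \tag{5}$$
Comparison with affine subsolutions of (1) gives
$$E^K_t(x,x')\ge R|x'-x|-C_Rt\qquad(0\le R\le K). \tag{6}$$

**Lemma 9.** For a continuous curve $\gamma$ on $[0,T]$, let
$$J(\gamma)=\sup\sum_iE_{t_i-t_{i-1}}\big(\gamma(t_{i-1}),\gamma(t_i)\big),$$
where the supremum is over partitions. Then $J(\gamma)=\int_0^TL(\gamma,\dot\gamma)$ if $\gamma$ is absolutely continuous, and $J(\gamma)=\infty$ otherwise. With one endpoint fixed, $J$ has compact sublevel sets.

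*Proof. Upper bound.* Let $u(t,x)=S_tg(x)$, and let $\gamma$ be absolutely continuous. For almost every $s$, with $x=\gamma(s)$, the derivatives $v=\dot\gamma(s)\in T_x$ and $\frac d{ds}u(s,\gamma(s))$ exist. The latter equals $U(1,v)$ for any blow-up $U$ of $u$ at $(s,x)$.

Suppose a $C^2$ function touches $U|_{\mathbb R\times T_x}$ strictly from above, with gradient $(\tau,p)$. Apply Lemma 1, normalize the resulting approximations to vanish at $0$, and rescale them by $R_{\varepsilon_n}$. By (P4), we obtain a subprofile for $(x,p,\delta-\tau)$, for every $\delta>0$. Thus $\tau+\bar H(x,p)\le0$, and so $\tau+p\cdot v\le L(x,v)$.

Hence $U|_{\mathbb R\times T_x}$ satisfies the constant-coefficient inequality $U_t+v\cdot DU\le L(x,v)$ in the viscosity sense. It follows that $U(1,v)\le L(x,v)$. Integrate in $s$, and apply the result to the cone data on each interval of a partition. This gives $J\le\int L$.

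*A local lower bound.* We show that if $v\in T_x$ and $x_r=x+rv+o(r)$, then
$$\liminf_{r\downarrow0}E_r(x,x_r)/r\ge L(x,v). \tag{7}$$
Let $w$ be a subprofile for $(x,p,\lambda)$, and let $h$ be a limit of $R_rw$ as $r\to\infty$. By (P5),
$$U=-\lambda t+p\cdot z+h(y)$$
is a limit subsolution of level $0$ of the tangent model. Choose $K$ with $U(0,\cdot)\le K|\cdot|$.

Let $V$ be any blow-up of $(t,x')\mapsto E^K_t(x,x')$ at $(0,x)$. By Lemma 7, it is a limit supersolution of the same model, and $V(0,\cdot)=K|\cdot|$. By (P1) and (P3), $U$ and $V$ are admissible for the coefficients $H_x$ and $A(x)$. Lemma 8 gives $V(1,v)\ge p\cdot v-\lambda$. Taking the supremum over subprofiles proves (7).

*Conclusion.* Suppose $J(\gamma)<\infty$. Complete any finite family of disjoint intervals of total length $\sigma$ to a partition. By (6), the increments over those intervals satisfy
$$\sum|\Delta\gamma|\le\big(J(\gamma)+C_0T+C_R\sigma\big)/R\qquad\text{for all }R>0.$$
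So $\gamma$ is absolutely continuous, and the sublevel sets of $J$ are equicontinuous. They are closed because $J$ is a supremum of continuous functionals.

Let $j(t)=J(\gamma|_{[0,t]})$. Then
$$j(t)-j(s)\ge E_{t-s}(\gamma(s),\gamma(t))\ge-C_0(t-s).$$
Thus $j(t)+C_0t$ is nondecreasing, and (7) gives $j'\ge L(\gamma,\dot\gamma)$ almost everywhere. Hence $J(\gamma)\ge\int j'\ge\int L$. ∎

Lemma 9 and (5) prove the inequality "$\le$" in Theorem B. It remains to construct a minimizing curve, and here we use convexity.

Let $u_1,u_2$ be equi-Lipschitz solutions of (1), and put
$$\hat u=-\kappa\log\big(e^{-u_1/\kappa}+e^{-u_2/\kappa}\big),\qquad\kappa=\sqrt\varepsilon.$$
The space-time gradient of $\hat u$ is a convex combination of those of $u_1$ and $u_2$. Its Hessian differs from the same combination of Hessians by $O(1/\kappa)$. By convexity of $H$, $\hat u-C\sqrt\varepsilon\,t$ is a subsolution of (1). Also $|\hat u-\min(u_1,u_2)|\le\kappa\log2$. Comparison for (1) and monotonicity now give, in the limit,
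$$S_t\min(g_1,g_2)=\min(S_tg_1,S_tg_2).$$

Let $K\ge\mathrm{Lip}(g)+1$. Then $g$ is a locally uniform limit of finite minima of the cones $g(x_i)+K|\cdot-x_i|$. Therefore
$$S_tg(x')=\inf_x\big[g(x)+E^K_t(x,x')\big].$$
By (6), the sets of minimizers are nonempty and compact. They decrease with $K$, so they have a common point. Thus
$$S_tg(x')=\min_x\big[g(x)+E_t(x,x')\big].$$

Let $u(s,\cdot)=S_sg$ have space-time Lipschitz constant $M$. On a dyadic partition of $[0,t]$, choose minimizers $x_i$ successively backwards from the endpoint $x$. By (5), for $i<j$,
$$E_{t_j-t_i}(x_i,x_j)\le u(t_j,x_j)-u(t_i,x_i). \tag{8}$$
By (6) with $R=M+1$, the polygonal interpolations are uniformly Lipschitz. Let $\gamma$ be a limit as the mesh tends to zero. Since $E$ is lower semicontinuous, (8) holds between any two times on $\gamma$. Hence $J(\gamma)\le u(t,x)-g(\gamma(0))$, and Lemma 9 completes the proof. ∎

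## 7. Proof of Theorem C

We follow the semigroup approach to large deviations [FK]. The SDE is weakly well posed by the Stroock–Varadhan theorem. Itô's formula for $W^{2,1}_q$ functions, applied to $e^{-u/\varepsilon}$, gives
$$S^\varepsilon_tg(x)=-\varepsilon\log\mathbf E_x\,e^{-g(X^\varepsilon_t)/\varepsilon}$$
for bounded smooth data, and hence for bounded Lipschitz data.

Let $\Phi(\gamma)=\sum_{i=1}^ng_i(\gamma(t_i))$, where $0<t_1<\dots<t_n=T$ and the $g_i$ are bounded and Lipschitz. The Markov property, Theorem A, and Theorem B with time reversed give
$$-\varepsilon\log\mathbf E\,e^{-\Phi(X^\varepsilon)/\varepsilon}\ \longrightarrow\ S_{t_1}\big(g_1+S_{t_2-t_1}(g_2+\cdots)\big)(x_0)=\inf(I+\Phi).$$
Since $H(x,0)=0$, we have $L\ge0$. By Lemma 9, $I$ is a good rate function.

The coefficients are bounded, so the laws are exponentially tight. Every sequence $\varepsilon\to0$ therefore has a subsequence satisfying a large deviation principle with some good rate function $\tilde I$ [FK, Chapter 3]. Varadhan's lemma gives $\inf(\tilde I+\Phi)=\inf(I+\Phi)$ for all $\Phi$ as above.

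Take $g_i=K\min(1,|\cdot-x_i|)$ and let $K\to\infty$. Then $I$ and $\tilde I$ have the same infimum on every set $\{\gamma:\gamma(t_i)=x_i,\ 1\le i\le n\}$. A good rate function on path space is the supremum of these finite-dimensional projections. So $\tilde I=I$, and the whole family satisfies the principle. ∎

## 8. Proof of Proposition E

Let $\sigma(x)=(\mathrm{sgn}\,x_1,\mathrm{sgn}\,x_2)$, and set
$$H(x,p)=\sigma\cdot p-\sigma_1\sigma_2+2(|p|-3)_+,\qquad g(x)=|x_1+x_2|-|x_1-x_2|.$$
This Hamiltonian is convex and satisfies (H) with $m=1$.

First take $A=I$. The solution of the linear equation obtained by dropping $2(|p|-3)_+$ is a supersolution of (1). It is odd in $x_2$. Hence $S_tg(0)\le0$.

Now let $\alpha=1/20$, and let $A$ have diagonal entries $1$ and off-diagonal entries $1-\alpha^2$. Put
$$r=y_1+y_2,\quad s=y_1-y_2,\quad\beta(s)=\sqrt{s^2+\alpha^2},\quad w(y)=\tfrac18\beta(r)-2\beta(s).$$
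Then $|Dw|<3$ and $-\mathrm{tr}(AD^2w)\le\frac15-\frac14\beta''(r)$. Write $G=H(y,Dw)-\mathrm{tr}(AD^2w)$. There are three cases.

- If $y_1y_2>0$, then $G\le\frac14-1+\frac15$.
- If $y_1y_2<0$ and $|s|\ge\alpha$, then $G\le-2\sqrt2+\frac65$.
- If $y_1y_2<0$ and $|s|<\alpha$, then $|r|<\alpha$, so $G\le\frac65-\frac5{2\sqrt2}$.

In each case $G<-\frac12$. Thus $t/2+\varepsilon w(x/\varepsilon)-\varepsilon$ is a subsolution of (1), and it starts below $g$. Hence $S_tg(0)\ge t/2$.

Both limits are Ishii solutions of the same first-order problem, so the first is not maximal. ∎

## Appendix. Proof of Proposition 6

**An elliptic estimate.** Suppose that $w\in W^{2,q}_{\mathrm{loc}}(\mathbb R^d)$ with $q>d$, that $Dw$ is bounded, and that
$$|\mathrm{tr}(A(\varepsilon y)D^2w)-H(\varepsilon y,Dw)|\le K_0\quad\text{a.e.},\qquad0<\varepsilon\le1.$$
We claim that $\|Dw\|_\infty\le M(K_0)$.

Otherwise take $w_n$ with $M_n=\|Dw_n\|_\infty\to\infty$, and points $y_n$ with $|Dw_n(y_n)|\ge M_n/2$. Put $\ell_n=M_n^{1-m}$ and
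$$v_n(y)=\frac{w_n(y_n+\ell_ny)-w_n(y_n)}{M_n\ell_n}.$$
By interior $W^{2,q}$ estimates, a subsequence converges in $C^1_{\mathrm{loc}}$ to a function $v$ with
$$|Dv|\le1,\qquad Dv(0)\ne0,\qquad c|Dv|^m\le\mathcal Av\le C|Dv|^m.$$
Here $\mathcal A=\mathrm{tr}(\tilde A(y)D^2)$, and $\tilde A$ satisfies (A). We obtain a contradiction by showing that $v$ is constant.

*Case $m<2$.* Put $\mu=\max(m,3/2)$ and $\nu=(2-\mu)/(\mu-1)$. Then $\mathcal Av\ge c|Dv|^\mu$. On the annulus $\rho<|y-y_0|<3\rho$, consider
$$\beta=K(3\rho-|y-y_0|)^{-\nu}.$$
Since $\mu(\nu+1)=\nu+2$, we have $\mathcal A\beta<c|D\beta|^\mu$ for a large $K$ independent of $\rho$ and $y_0$. So $v-\beta$ has no interior maximum, and
$$\sup_{B_{2\rho}(y_0)}v\le\sup_{B_\rho(y_0)}v+K\rho^{-\nu}.$$
Summing over dyadic radii gives
$$\sup v\le\sup_{B_\rho(y_0)}v+K'\rho^{-\nu}\qquad\text{for all }y_0,\rho. \tag{9}$$
Together with $|Dv|\le1$, this shows that $v$ is bounded.

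Translate $v$ along a minimizing sequence. A limit $\tilde v$ attains its minimum $\inf v$ and satisfies $\tilde{\mathcal A}\tilde v\le C|D\tilde v|$ for an operator of the same type. By the strong maximum principle [GT, Theorem 9.6], $\tilde v$ is constant. Now (9) gives $\sup v=\inf v$.

*Case $m=2$.* For small $\alpha>0$ and large $\alpha'$, the functions $W=e^{-\alpha v}$ and $Z=e^{-\alpha'v}$ satisfy $\mathcal AW\le0\le\mathcal AZ$. We use two estimates whose constants do not depend on $\rho$:

- the weak Harnack inequality, which bounds some $L^{p_0}$ average of a nonnegative supersolution over $B_{2\rho}$ by a multiple of its infimum there [GT, Theorem 9.22];
- the local maximum principle, which bounds the supremum of a nonnegative subsolution on $B_\rho$ by a multiple of its $L^p$ average over $B_{2\rho}$, for any $p>0$ [GT, Theorem 9.20].

Together they give $\sup_{B_\rho}e^{-v}\le C\inf_{B_\rho}e^{-v}$, so $v$ is bounded. The functions $W-\inf W$ and $Z-\inf Z$ are then comparable. Applying both estimates to them gives
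$$\sup_{B_\rho}(Z-\inf Z)\le C\inf_{B_\rho}(W-\inf W)\longrightarrow0\qquad(\rho\to\infty).$$
Thus $v$ is constant, and the claim is proved.

**The parabolic problem.** Replace $H(x,p)$ by $H(x,\pi_Rp)$, where $\pi_R$ is the projection onto the ball of radius $R>\|Dg\|_\infty$. This Hamiltonian is bounded and globally Lipschitz in $p$. Parabolic $L^q$ theory [Li, Chapter VII] and a fixed point argument give a global strong solution. Its gradient is bounded and uniformly continuous on finite time intervals.

Differences of solutions satisfy linear equations with bounded drift, so comparison holds. Let $K_0$ bound $|H(x,Dg)-\varepsilon\,\mathrm{tr}(AD^2g)|$. Comparison with $g\pm K_0t$, and then with time translates, gives $|u_t|\le K_0$.

Choose $R>\max(M(K_0),\|Dg\|_\infty)$. As long as $\|Du(t)\|_\infty\le R$, the elliptic estimate applies to $u(t,\varepsilon y)/\varepsilon$ for almost every $t$, and gives $\|Du(t)\|_\infty\le M(K_0)$. This norm is continuous in $t$, so it never reaches $R$. Hence $u$ solves (1) with the required bound. The remaining assertions follow from comparison. ∎
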